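\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\red}{red}

\title{Algebraic integrability in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic algorithm that decides whether a plane foliation over a number field has a rational first integral, with no restriction on its degree or genus. The running time is polynomial in the size of the equation and in a given bound for the number of infinitely near dicritical singularities. We also bound the degree of a first integral linearly in the degree of the foliation and in one local invariant, unless the foliation has a small integrating factor of one of six types.
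\end{abstract}

\maketitle

\section{Introduction}

In 1891 Poincar\'e \cite{Poi} asked how to recognize that a planar polynomial differential equation has a rational first integral. He worked mainly with non-degenerate singularities, and he tried to bound the degree $N$ of the integral by the degree $d$ of the equation and the exponents at its singular points. Lins Neto \cite{LN} showed that such a bound cannot hold without exceptions.

For a long time the available algorithms needed extra information. If a bound on $N$ is given, the problem can be solved in time polynomial in that bound \cite{Che,BCCW}. A bound is known when there is only one dicritical divisor \cite{GM}, and for non-isotrivial pencils of given genus $g\geq 2$ \cite{PS,Vas}. Galindo, Monserrat and P\'erez-Callejo \cite{GMP} take as input the foliation, its dicritical configuration and a genus $g\neq 1$. Apart from one inconclusive case, they decide whether there is a first integral of that genus.

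Huang, Liu and Zhang \cite{HLZ} have recently proved that the problem is decidable in general. They show that, above a computable threshold for $N$, there is an integrating factor of bounded degree. Their procedure is far from polynomial, for three reasons. The threshold contains the fifth power of $\prod\max(a_p,b_p)$, where $-a_p/b_p$ runs over the eigenvalue ratios of a reduced model. In the logarithmic case they construct a function whose degree may be exponential. In the elliptic case they enumerate abelian varieties and their endomorphisms. Moreover, an expanded first integral can have exponentially many terms \cite[Section 7]{HLZ}, so a fast algorithm must decide without writing it down.

\emph{Our \textbf{main results} are Algorithm \ref{alg} and Corollary \ref{main}. Given a foliation over a number field and a bound $n$ for the number of points of its dicritical configuration, algebraic integrability is decided deterministically in time polynomial in $n$ and in the bit size of the equation. For non-degenerate singularities only the equation is needed, and the time is polynomial in its size and in the largest modulus of an eigenvalue ratio.}

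The first ingredient is an answer to Poincar\'e's question in its original form. For non-degenerate singularities, Theorem \ref{bound} states that
\[
N\leq 4704\,d\sum_{\text{saddles}}\Big(\lambda+\frac1\lambda-2\Big)+42(d+2),
\]
where $-\lambda$ is the eigenvalue ratio at a saddle, unless the foliation has a small integrating factor of one of six types. Only the sizes of the exponents enter, and not their numerators or denominators. For arbitrary singularities the sum is replaced by an invariant which we call the \emph{defect}. The base change by a line, the use of the Hodge index theorem on it and the list of six types are in \cite[Sections 2--4]{HLZ}. What is new is to apply the inequality to whole reduced fibres. It then bounds the variance of the multiplicities by a single self-intersection number.

The second ingredient, Theorem \ref{ell}, decides the elliptic case by linear algebra over $\Q$. The third treats the logarithmic case. There we use Risch's reduction at two primes \cite{Ris} and fast multiplication in a Jacobian, as in \cite{Com}. The height estimate in Lemma \ref{height} keeps the bit size of this computation polynomial.

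We point out two limitations. The time is polynomial in $n$ and not in $\log n$, and Example \ref{exlin} shows the obstacle to improving this. Also, when $N$ is large the algorithm returns the first integral in closed form and does not compute $N$.

Section \ref{sec2} fixes the notation and defines the defect. Section \ref{sec3} proves the three ingredients and ends with the algorithm. Section \ref{sec4} gives examples.

\section{Preliminaries}\label{sec2}

\subsection{Foliations and blowups}
Let $\F$ be a foliation of degree $d\geq1$ on the complex projective plane. It has at most $3d$ invariant lines, so we may choose coordinates in which the line at infinity is not invariant. On the affine plane, $\F$ is given by $\omega=A\,dx+B\,dy$ with $A,B$ coprime, or by $v=B\partial_x-A\partial_y$.

Let $Z\to\PP^2$ be the composition of the blowups at (infinitely near) points $p_1,\dots,p_n$. Write $L^*$ and $E_i^*$ for the total transforms of a line and of the exceptional divisors, and $\tF$ for the strict transform of $\F$. The divisor $E_i$ is \emph{dicritical} if it is not invariant. Let $\nu_i$ be the multiplicity of the foliation at $p_i$. Set $l_i=\nu_i+1$ if $E_i$ is dicritical and $l_i=\nu_i$ otherwise. Then \cite{Bru}
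\[
K_{\tF}=(d-1)L^*-\sum(l_i-1)E_i^*,\qquad \N:=K_{\tF}-K_Z=(d+2)L^*-\sum l_iE_i^*.
\]
At a point of $\PP^2$ the multiplicity is at most $d+1$. After the blowup of $p_i$, some coefficient of the new $1$-form restricts to $E_i$ as a non-zero polynomial of degree at most $\nu_i+1$. So the multiplicity grows by at most one in each step, and
\begin{equation}\label{li}
l_i\leq d+n+1.
\end{equation}

\subsection{The defect}
The \emph{dicritical configuration} $\mathcal B_\F$ consists of the centres of the reduction of singularities which produce dicritical divisors, together with the points preceding them. Let $Z_\F$ be its blowup. For a $\Q$-divisor $G$ on $Z_\F$, let $G^\flat$ be the unique $\Q$-divisor that is orthogonal to the non-dicritical exceptional curves and differs from $G$ by a combination of them.

\begin{definition}
The \emph{defect} of $\F$ is the rational number $e=-(\N^\flat)^2$, computed on $Z_\F$.
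\end{definition}

\begin{lemma}\label{defect}
\begin{enumerate}[label=(\alph*)]
\item If $\mathcal B_\F$ has at most $n$ points, then $e\leq n(d+n+1)^2$.
\item If $\F$ has a rational first integral and its singularities are non-degenerate, then $e=\sum(\lambda+1/\lambda-2)$. The sum runs over the singularities with negative eigenvalue ratio $-\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Exceptional curves span a negative definite space. Hence $e\leq-\N^2\leq\sum l_i^2$, and (a) follows from (\ref{li}).

In (b), each singularity is either a saddle, which is not dicritical, or a node equivalent to $px\partial_x+qy\partial_y$ with $p,q$ coprime positive integers. Over a node the centres form a chain. Only the last divisor is dicritical, and $l_i=1$ except at the last centre, where $l_i=2$. The exceptional classes over the node which are orthogonal to the non-dicritical curves are the multiples of $\sum c_iE_i^*$, where the $c_i$ are the multiplicities of $y^p=x^q$. One has $\sum c_i^2=pq$ and $\sum l_ic_i=p+q$. Therefore
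\[
e=\sum_{\text{nodes}}\frac{(p+q)^2}{pq}-(d+2)^2 .
\]
By the Baum--Bott formula \cite[Chapter 3]{Bru}, the sum of $\mathrm{tr}^2/\det$ of the linear parts over all singularities is $(d+2)^2$. This gives (b).
\end{proof}

\subsection{Rational first integrals}
Assume that $\F$ is \emph{algebraically integrable}, that is, it has a rational first integral. Let $f$ be a primitive (non-composite) one and $N$ its degree. Its pencil of level curves is determined by $\F$. It defines a morphism $f:Z_\F\to\PP^1$ with connected fibres, and the exceptional curves contained in fibres are exactly the non-dicritical ones \cite[Subsection 3.1]{GMP}. Let $D$ be a general fibre, $D_t$ the fibre over $t$ and $U_t$ its reduced support. Since $df$ vanishes to order $m-1$ along a component of multiplicity $m$,
\begin{equation}\label{darboux}
\N\sim 2D-\sum_t(D_t-U_t).
\end{equation}
We choose the coordinate on $\PP^1$ so that $D_\infty$ is reduced.

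\subsection{Computations over number fields}\label{comp}
A number field $k$ is given by a minimal polynomial, and polynomials are written densely. \emph{Size} means bit size. The following tasks can be done in deterministic polynomial time.
\begin{enumerate}[label=(C\arabic*)]
\item Linear algebra over $k$ and over $k[x,y]$, factorization in $k[x,y]$ \cite{Len}, and adjunction of a root of a polynomial.
\item The embedded resolution of a reduced plane curve over $k$. One centre in each Galois orbit is computed, with coordinates in its own field of definition \cite{Chi,Tei}.
\item The computation of the zeta function of a plane curve over $\mathbb F_{p^a}$, the time being polynomial in $p$, $a$ and the degree \cite{LW}.
\end{enumerate}

We also use the extactic polynomial $\mathcal E_M=\det\big(v^i(\mu_j)\big)$, the Wronskian of the monomials $\mu_j$ of degree at most $M$ \cite{Per,Che}. It vanishes if there is a first integral of degree at most $M$. It is divisible by the equation of every irreducible invariant curve of degree at most $M$. If $\mathcal E_M=0$, the monomials are linearly dependent over the field of constants of $v$. Take a minimal relation with one coefficient equal to $1$. Its coefficients are quotients of minors, and one of them is a non-constant first integral. By (C1), all this is computed in time polynomial in $M$ and in the size of $\omega$.

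\section{Rational first integrals in polynomial time}\label{sec3}

We first show that a first integral of large degree comes from a closed $1$-form of small degree. Then we give a test for each of the two kinds of form that occur. The algorithm is stated at the end of the section.

\subsection{A linear bound for the degree}
In this subsection $\F$ is algebraically integrable. The letter $C$ denotes a non-exceptional component of a fibre, $m_C$ its multiplicity and $d_C$ its degree. For each $t$, the numbers $m_Cd_C/N$ with $C\subseteq D_t$ add up to $1$. The mean and the variance of $1/m_C$ for these weights are
\[
r_t=\frac1N\sum_{C\subseteq D_t}d_C,\qquad 
V_t=\sum_{C\subseteq D_t}\frac{m_Cd_C}{N}\Big(\frac1{m_C}-r_t\Big)^2 .
\]
Intersecting (\ref{darboux}) with $L^*$ gives
\begin{equation}\label{sum}
\sum_t(1-r_t)=2-\frac{d+2}{N}.
\end{equation}

\begin{lemma}\label{var}
One has $e\geq0$ and $N\sum_tV_t\leq de$.
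\end{lemma}

\begin{proof}
The divisor $U_t^\flat$ is supported in $D_t$, so $e_t:=-(U_t^\flat)^2\geq0$ by Zariski's lemma. By (\ref{darboux}), $e=\sum e_t$. If $e_t=0$, then $U_t^\flat$ is proportional to $D_t$, all the $m_C$ in $D_t$ are equal, and $V_t=0$.

Let $\ell\subset Z_\F$ be a general line. It avoids the exceptional curves and the singularities of $\tF$, and it is transverse to the support of every singular fibre. Let $S$ be the minimal resolution of the normalization of $\ell\times_{\PP^1}Z_\F$. It is irreducible, because the general fibre of $f$ is. It carries a fibration $\pi:S\to\ell$, a map $q:S\to Z_\F$ of degree $N$, and the diagonal section $\Delta$.

Near a point of $\ell$, choose coordinates $(u,z)$ in which $f$ is $z^m$, and parametrize $\ell$ by $(u(s),z(s))$. If $m>1$ we may take $z(s)=s$, and normalization separates the sheets $z=\zeta s$, $\zeta^m=1$. So in all cases $S$ has coordinates $(s,u)$ near $\Delta$, with $q(s,u)=(u,z(s))$. Hence $dq$ identifies the normal bundle of $\Delta$ with the tangent bundle of $\tF$ along $\ell$, and $\Delta^2=1-d$. The divisor $W=\Delta-\frac1Nq^*L^*$ is orthogonal to the fibres of $\pi$, and
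\[
W^2=1-d-\frac2N+\frac1N\geq-d .
\]

Let $e_t>0$ and $x\in\ell\cap C$ with $C\subseteq D_t$. Let $G_x$ be the part of $q^*U_t^\flat$ supported in $\pi^{-1}(x)$. Since $f|_\ell$ has local degree $m_C$ at $x$, we have $q_*G_x=m_CU_t^\flat$. By the projection formula and transversality,
\[
G_x^2=-m_Ce_t,\qquad G_x\cdot\Delta=1,\qquad G_x\cdot W=1-m_Cr_t .
\]
The $G_x$ are pairwise disjoint. The divisor $W-\sum_x\frac{W\cdot G_x}{G_x^2}G_x$ is orthogonal to the fibres, so its square is not positive, by the Hodge index theorem. There are $d_C$ points $x$ on $C$, and therefore
\[
\sum_{e_t>0}\frac{NV_t}{e_t}=\sum_{e_t>0}\ \sum_{C\subseteq D_t}d_C\frac{(1-m_Cr_t)^2}{m_Ce_t}\leq-W^2\leq d .
\]
The result follows from $e_t\leq e$.
\end{proof}

\begin{theorem}\label{bound}
Let $\F$ have degree $d$, defect $e$ and a primitive first integral $f$ of degree
\[
N>42\,(112\,de+d+2).
\]
Then there are weights $m_t\in\{1,2,3,4,6,\infty\}$, $t\in\PP^1$, with the following properties.
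\begin{enumerate}[label=(\alph*)]
\item The weights different from $1$ form one of the lists
\[
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).
\]
\item The numbers $a_C=1-m_C/m_t$, $C\subseteq D_t$, satisfy $\sum|a_C|d_C\leq224\,de+d+2$.
\item If $P_C$ is an equation of $C$, then $\eta=\omega/\prod P_C^{a_C}$ is a constant multiple of the closed form $df/\prod_t(f-t)^{1-1/m_t}$.
\item If $\F$ is defined over $k$, then so is the divisor $\sum a_CC$.
\end{enumerate}
\end{theorem}

\begin{proof}
Note that $15/112$ is the midpoint of $1/8$ and $1/7$. If $r_t\leq15/112$, put $m_t=\infty$. Otherwise, let $m_t$ be the least positive integer that minimizes $|r_t-1/m_t|$, so that $m_t\leq7$. In this case $V_t\geq(r_t-1/m_t)^2$, and so the mean of $(1/m_C-1/m_t)^2$ is at most $2V_t$. Every non-zero value of $|1/m_C-1/m_t|$ is at least $1/56$. Hence
\[
\varepsilon_t:=\sum_{C\subseteq D_t}\frac{m_Cd_C}{N}\Big|\frac1{m_C}-\frac1{m_t}\Big|\leq112\,V_t ,
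\]
and $N\sum_{m_t<\infty}\varepsilon_t\leq112\,de$ by Lemma \ref{var}.

Put $\sigma=\sum_{m_t<\infty}(1-1/m_t)$. Since $|r_t-1/m_t|\leq\varepsilon_t$, Equality (\ref{sum}) gives
\[
\Big|\sigma+\sum_{m_t=\infty}(1-r_t)-2\Big|\leq\frac{112\,de+d+2}{N}<\frac1{42}.
\]
Let $j$ be the number of infinite weights. As $3\cdot\frac{97}{112}>2+\frac1{42}$, we have $j\leq2$.
\begin{itemize}
\item If $j=2$, then $\sigma<\frac{30}{112}+\frac1{42}<\frac12$, so $\sigma=0$.
\item If $j=1$, then $\frac{41}{42}<\sigma<1+\frac{15}{112}+\frac1{42}<\frac76$, so the finite weights are $(2,2)$.
\item If $j=0$, then $\sigma=2$. Indeed, with weights at most $7$, the closest other values are $2-\frac1{30}$ and $2+\frac1{42}$, given by $(2,3,5)$ and $(2,3,7)$.
\end{itemize}
This proves (a).

The form $dt/\prod_{t'}(t-t')^{1-1/m_{t'}}$ has order zero at infinity. Its pull-back defines $\F$. It has order $m_C/m_t-1=-a_C$ along each $C$, and order zero along all other plane curves. This gives (c), and also $\sum a_Cd_C=d+2$. The negative terms of this sum have total absolute value at most $N\sum\varepsilon_t$, which gives (b). Finally, the pencil is unique and $a_C$ depends only on degrees and multiplicities in its fibre. So $\sum a_CC$ is fixed by $\mathrm{Aut}(\C/k)$, which is (d).
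\end{proof}

From now on, $\F$ is defined over a number field $k$ and is not assumed to be integrable. We consider \emph{closed} forms
\begin{equation}\label{eta}
\eta=\omega\Big/\prod_iP_i^{a_i},\qquad a_i\in\tfrac1{12}\Z\setminus\{0\},
\end{equation}
where the $P_i$ are irreducible in $k[x,y]$ and pairwise coprime. Let $\Gamma\subset\PP^2$ be the curve $\prod P_i=0$. Since $\eta$ is closed, it has non-zero order only along invariant curves. In particular, it has order zero along the line at infinity.

We say that $\eta$ is of the \emph{first kind} if all $a_i<1$. It is of the \emph{third kind} if $\max a_i=1$ and all $2a_i$ are integers. The last four lists in Theorem \ref{bound} give forms of the first kind, and the first two give forms of the third kind. In the next two subsections, $\sum|a_i|\deg P_i$ counts as part of the size of the input.

\subsection{Forms of the first kind}
Let $\eta$ be of the first kind and $Z\to\PP^2$ the minimal embedded resolution of $\Gamma$. The normalization of $Z$ in the field $\C(x,y)(\prod P_i^{a_i})$ is branched along a normal crossing divisor, so it has cyclic quotient singularities. Let $Y$ be its minimal resolution and $p:Y\to Z$ the induced map. The fibres of $p$ are unions of points and chains of rational curves.

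\begin{lemma}\label{holo}
The form $\eta$ is holomorphic on $Y$.
\end{lemma}

\begin{proof}
Along a curve which dominates a component of $P_i=0$ with ramification index $r$, the order of $\eta$ is the integer $r(1-a_i)-1>-1$. So the poles lie on curves contracted in $\PP^2$, and the intersection matrix of these curves is negative definite. The residue divisor of a closed meromorphic form is homologous to zero. Hence all residues vanish, and $\eta$ has local meromorphic primitives $u_\alpha$, which differ by constants.

Let $P$ be their common polar divisor and $s$ the canonical section of $\mathcal O(P)$. On each component $E$ of $P$, the products $u_\alpha s$ glue to a non-zero holomorphic section of $\mathcal O(P)|_E$. Thus $P\cdot E\geq0$ for all such $E$. Then $P^2\geq0$, and so $P=0$.
\end{proof}

As a consequence, near each fibre of $p$ we can write $\eta=du$, where $u$ is holomorphic and vanishes on that fibre.

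An \emph{$\F$-connection} on a line bundle $\mathcal L$ over $Z$ is a holomorphic connection along the leaves. That is, it is a map $\nabla:\mathcal L\to\mathcal L\otimes\mathcal O(K_{\tF})$ which satisfies the Leibniz rule for differentiation along $\tF$.

\begin{theorem}\label{ell}
Assume that $\F$ is defined by a form $\eta$ of the first kind. Then $\F$ is algebraically integrable if and only if some line bundle on $Z$ with class $c\neq0$ and $c^2\geq0$ has an $\F$-connection. In that case the bundle and the connection can be chosen over $k$.
\end{theorem}

\begin{proof}
Assume first that $\F$ is integrable. Every invariant branch through a point of $Z$ lifts into the curve $u=0$, so there are only finitely many such branches. Hence the primitive pencil has no base points on $Z$. Its class $D$ satisfies $D^2=0$. Declaring the sections of the pencil horizontal defines an $\F$-connection on $\mathcal O(D)$, because they generate this bundle and their quotients are first integrals. The pencil is unique, so everything is defined over $k$.

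Conversely, let $(\mathcal L,\nabla)$ be as in the statement and put $T=i\eta\wedge\overline\eta$. We first show, by a variant of Bott's vanishing argument, that
\begin{equation}\label{orth}
p^*c\cdot[T]=0 .
\end{equation}
Let $\Sigma\subset Y$ be the preimage of the singular set of $\tF$. Outside that singular set, extend $\nabla$ to a smooth connection compatible with the holomorphic structure. Let $\Theta_1$ be the pull-back of its curvature to $Y\setminus\Sigma$. A holomorphic connection on a curve is flat, so $\Theta_1$ vanishes on the leaves and $\Theta_1\wedge T=0$. Let $\Theta_0$ be the curvature of a smooth connection on $p^*\mathcal L$ over all of $Y$. Then $\Theta_0-\Theta_1=d\xi$ for a smooth $1$-form $\xi$ on $Y\setminus\Sigma$.

Write $\eta=du$ on a neighbourhood of $\Sigma$, with $u|_\Sigma=0$. Let $\varphi$ be a smooth function with compact support in that neighbourhood and equal to $1$ near $\Sigma$. Let $\chi_\epsilon=\chi(|u|^2/\epsilon)$, where $\chi$ is smooth, compactly supported and equal to $1$ near $0$. The function $1-\varphi\chi_\epsilon$ vanishes near $\Sigma$, and $d\chi_\epsilon\wedge T=0$. By Stokes' theorem,
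\[
\int_Y(1-\varphi\chi_\epsilon)\,\Theta_0\wedge T=\int_Y\chi_\epsilon\,d\varphi\wedge\xi\wedge T .
\]
The form $d\varphi\wedge\xi$ is smooth on $Y$, and $\chi_\epsilon\to0$ almost everywhere as $\epsilon\to0$. This gives (\ref{orth}).

The class $[T]\in H^{1,1}(Y,\R)$ is non-zero and has square zero. Since $(p^*c)^2\geq0$, Equality (\ref{orth}) and the Hodge index theorem show that $p^*c$ is a non-zero multiple of $[T]$. Hence
\[
H=\ker\big(\cup\,p^*c:H^1(Y,\Q)\to H^3(Y,\Q)\big)
\]
is a rational Hodge substructure, and $\eta\in H^{1,0}$. Every $\phi\in H^{1,0}$ satisfies $\int i\phi\wedge\overline\phi\wedge T=0$, and so $\phi\wedge\eta=0$. Integration of the forms in $H^{1,0}$ maps $Y$ to a quotient of its Albanese variety. This map is non-constant, and it is constant along the leaves. Therefore the leaves are algebraic and $\F$ has a rational first integral.
\end{proof}

\begin{proposition}\label{elltest}
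The condition in Theorem \ref{ell} can be decided in polynomial time.
\end{proposition}

\begin{proof}
Compute the centres $p_1,\dots,p_n$ of $Z\to\PP^2$ by (C2). Their number is polynomial in $\deg\Gamma$. Let $\mathcal V$ be a homogeneous vector field of degree $d$, over $k$, which defines $\F$. The $\F$-connections on $\mathcal O_{\PP^2}(b)$ are the operators $s\mapsto\mathcal V(s)-\kappa s$, where $\kappa$ is homogeneous of degree $d-1$.

In a local frame at $p_i$, a connection reads $s\mapsto w(s)-\kappa_is$, where $w$ generates the foliation. Blow up $p_i$ and twist the bundle by $-m_iE_i$. If $z$ is a local equation of $E_i$, the new generator is $z^{1-l_i}w$ and the new coefficient is
\begin{equation}\label{conn}
z^{1-l_i}\big(\kappa_i-m_i\,w(z)/z\big).
\end{equation}
So $bL^*-\sum m_iE_i^*$ has an $\F$-connection if and only if, for some $\kappa$, all the successive functions (\ref{conn}) are regular.

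By the last assertion of Theorem \ref{ell}, we may take $\kappa$ over $k$ and the $m_i$ constant on Galois orbits. It is then enough to impose regularity at one centre of each orbit. This is a homogeneous linear system over $\Q$ in $b$, the $m_i$ and the coordinates of $\kappa$. It involves only jets of order at most $\sum(l_i+1)$, which is polynomial by (\ref{li}). The coefficients of these jets are polynomials in the coordinates of the preceding centres, and their degrees and coefficient sizes are polynomially bounded. So the system can be written down and solved in polynomial time.

Let $\Lambda$ be the projection of its solution space to the coordinates $(b,m_i)$. The condition holds if and only if $b^2-\sum m_i^2$ is not negative definite on $\Lambda$. This is checked by diagonalization over $\Q$.
\end{proof}

\subsection{Forms of the third kind}
Let $X$ be the curve $y^2=S(x)$, where $S$ is squarefree of degree $2g+1\geq3$ with algebraic coefficients. Let $\iota$ be its hyperelliptic involution and $\infty$ its point at infinity. We write $h$ for the absolute logarithmic height, and $H\geq1$ for a bound on the heights of the coefficients and roots of $S$.

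For an effective divisor $G$ on $X\setminus\{\infty\}$, let $h(G)$ be the largest height of the $x$-coordinates of its points. Let $\red G$ be the effective divisor of least degree which is linearly equivalent to $G$ modulo multiples of $\infty$. Such a \emph{reduced} divisor has degree at most $g$ and contains no pair $P+\iota P$. There is an absolute constant $c_0\geq2$, which we take to be an integer, such that
\begin{equation}\label{add}
h(\red G)\leq(g+\deg G)^{c_0}\,(h(G)+H).
\end{equation}
Indeed, remove the pairs $P+\iota P$ from $G$, and take a function $a(x)+b(x)y$ vanishing on $G$ with least pole order at $\infty$. This order is at most $g+\deg G$. The coefficients of $a$ and $b$ are minors of a matrix of Taylor coefficients of $x^i$ and $x^iy$ at the points of $G$. The $x$-coordinates of $\red G$ are roots of $a^2-Sb^2$, which gives (\ref{add}).

Over $k$, the same linear algebra computes $\red G$ and a function realizing the equivalence in polynomial time. A reduced divisor $A$ over $k$ is stored as its Mumford pair of polynomials. The size of this pair is polynomial in $h(A)$ and in the sizes of $k$ and $S$.

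Iterating (\ref{add}) gives only exponential bounds. The next lemma provides the contraction we need.

\begin{lemma}\label{height}
Let $A$ be a reduced divisor, $b\geq g(2g+3)$ an integer and $A'=\red(bA)$. Then
\[
h(A)\leq\frac gb\,h(A')+O(g^4H),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\mathfrak B\subset\PP^1$ be the set of the $2g+2$ branch points. We may assume that $h(A)=h(w_1)$, where $w_1\notin\mathfrak B$ is the $x$-coordinate of a point of $A$. Let $F_1$ have divisor $bA-A'$ outside $\infty$, and put
\[
F=F_1/\iota^*F_1,\qquad \phi=F+1/F\in\overline\Q(x).
\]
Write the polar divisor of $\phi$ as $b\sum\mu_jw_j$, and set $\mu=\sum\mu_j$ and $n=b\mu=\deg\phi$. From the divisor of $F$ we get
\begin{equation}\label{mu}
\mu_1\geq1-\frac gb,\qquad\mu\leq g+\frac gb,\qquad\sum\mu_jh(w_j)\leq g\,h(w_1)+\frac gb\,h(A').
\end{equation}
The function $\phi^2-4=(F-1/F)^2$ is $S$ times a square. So $1-4/\phi^2$ has odd order exactly at the points of $\mathfrak B$.

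Fix a place of a number field containing all the data. Let $|x|_+=\max(1,|x|)$, and let $[x,x']=|x-x'|/(|x|_+|x'|_+)$ be the chordal distance on $\PP^1$. Let $\delta$ be the minimum of $1$ and the distances between distinct points of $\mathfrak B$. Let $\beta\in\mathfrak B$ be a point nearest to $w_1$. Below, $\gamma$ stands for $1$ at a finite place and for a suitable absolute constant at an infinite place. The function
\[
\psi(x)=|\phi(x)|\prod_j[x,w_j]^{b\mu_j}
\]
has the form $|\Phi(x)|/|x|_+^n$, where $\Phi$ is a polynomial of degree at most $n$. We claim that
\begin{equation}\label{local}
\psi(w_1)\leq(\gamma/\delta)^n\,[w_1,\beta]^{b\mu_1}.
\end{equation}

The claim is invariant under $x\mapsto1/x$, so we assume $|\beta|\leq1$. If this moves $w_1$ to infinity, the estimates below are read by continuity. Put $r=\min(|w_1-\beta|,\delta)$. For $0<\rho<r$, the disc $|x-\beta|\leq\rho$ contains no other point of $\mathfrak B$. So the number of zeros minus poles of $1-4/\phi^2$ in this disc is odd.

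At a finite place, this number is the slope of the logarithm of the Gauss norm of $1-4/\phi^2$ as a function of $\log\rho$. If the Gauss norm of $\phi$ exceeded $1$ at some radius $\rho$, that slope would be zero nearby. Hence $\phi$ has Gauss norm at most $1$ at radius $r$. It follows that $|\Phi|\leq[w_1,\beta]^{b\mu_1}$ on the disc of radius $r$. Thus
\[
\psi(w_1)\leq([w_1,\beta]/r)^n\,[w_1,\beta]^{b\mu_1}.
\]

At an infinite place, each circle $|x-\beta|=\rho$ contains a point where $|\phi|\leq2$. Otherwise $1-4/\phi^2$ would have winding number zero on it. At such a point $|\Phi|\leq\gamma^n[w_1,\beta]^{b\mu_1}$. Choose $n+1$ such points $x_0,\dots,x_n$, with radii equally spaced in $[r/4,3r/4]$. Then $|x_i-x_j|\geq|i-j|r/2n$. Lagrange interpolation gives the same bound for $\psi(w_1)$ as above, up to a factor $\gamma^n$. In both cases $[w_1,\beta]/r\leq\gamma/\delta$, and (\ref{local}) follows.

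Every $\beta'\neq\beta$ in $\mathfrak B$ satisfies $[w_1,\beta']\geq\delta/\gamma$. Hence
\[
[w_1,\beta]\leq(\gamma/\delta)^{2g+1}\prod_{\beta'\in\mathfrak B}[w_1,\beta'].
\]
Now take logarithms in (\ref{local}) and sum over all places with the usual weights. By the product formula,
\[
\sum\log\psi(w_1)=-n\,h(w_1)-b\sum_j\mu_jh(w_j),\qquad\sum\log[w_1,\beta']\leq-h(w_1),
\]
and $\sum\log(\gamma/\delta)=O(g^2H)$. Dividing by $b$, we obtain
\[
(2g+2)\mu_1h(w_1)\leq\mu\,h(w_1)+\sum_j\mu_jh(w_j)+O(g^4H).
\]
By (\ref{mu}), $\big(2-g(2g+3)/b\big)h(w_1)\leq\frac gb\,h(A')+O(g^4H)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{abel}
Let $\theta=R(x)\,dx/\sqrt{S(x)}$, with $R\in k(x)$ and $S\in k[x]$ squarefree. Assume that, on the smooth projective curve with function field $\C(x,\sqrt S)$, the form $\theta$ has poles and all of them are simple. Then one can decide in polynomial time whether $\theta$ is a constant multiple of $dF/F$ for a rational function $F$ on that curve.
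\end{proposition}

\begin{proof}
Adjoin one residue to $k$ and divide $\theta$ by it. If some residue is now irrational, the answer is no. Otherwise, scale $\theta$ so that its residues are integers. In genus zero the answer is then yes. In positive genus, adjoin a branch point and move it to infinity, so that the curve is $X$ as above.

No pole lies over a branch point. So the residue divisor is $G-\iota G$, with $G=\sum n_jG_j$, where $G_j$ is the sum of the points with residue $n_j>0$. Each $G_j$ is defined over $k$, and the $n_j$ have polynomial size.

There are two primes of good reduction whose residue characteristics are distinct, odd and polynomially bounded. Using (C3), compute the product $m$ of the numbers of rational points of the two reduced Jacobians. Torsion prime to the characteristic injects under reduction, so $m$ annihilates the $k$-rational torsion of the Jacobian. We claim that the answer is yes if and only if
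\begin{equation}\label{test}
\red(mG)=0\quad\text{and}\quad m\theta=d\log(F_1/\iota^*F_1),
\end{equation}
where $F_1$ has divisor $mG$ outside $\infty$. These conditions are clearly sufficient. Conversely, if the answer is yes, then $G-\iota G\sim2(G-(\deg G)\infty)$ is torsion, which gives the first condition. The difference of the two sides of the second is holomorphic, and an integer multiple of it is a logarithmic derivative. So it vanishes.

To check (\ref{test}), put $b=2g(3g)^{c_0}$ and
\[
G^{(i)}=\sum_j\lfloor mn_j/b^i\rfloor G_j,\qquad A_i=\red G^{(i)}.
\]
Then $G^{(i)}=0$ for some polynomially bounded $i$. Also $G^{(i)}=bG^{(i+1)}+B_i$, where $B_i$ is effective of polynomial degree and height. For decreasing $i$, compute $A_i=\red(bA_{i+1}+B_i)$ and a function $\varphi_i$ realizing this equivalence. If $A_0=0$, we may take $F_1=\prod\varphi_i^{b^i}$, and the second condition becomes
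\[
m\theta=\sum_ib^i\,d\log(\varphi_i/\iota^*\varphi_i).
\]

It remains to control the sizes. We have $\red(bA_{i+1})=\red(A_i+\iota\red B_i)$. So (\ref{add}) and Lemma \ref{height} give
\[
h(A_{i+1})\leq\tfrac12\big(h(A_i)+h(\red B_i)+H\big)+O(g^4H).
\]
By (\ref{add}), $h(\red B_i)$ is polynomially bounded. Hence, \emph{if $A_0=0$}, all the $A_i$ have size bounded by a fixed polynomial in the size of the input. We run the computation and answer no as soon as some $A_i$ exceeds this bound. All steps then take polynomial time.
\end{proof}

Let $\eta$ be of the third kind. Choose a line $\ell$, other than the line at infinity, which is transverse to $\Gamma$ and avoids the singularities of $\F$. One with small integer coefficients is found in polynomial time. The restriction $\eta|_\ell$ has order $-a_i$ at the points of $P_i=0$, so it satisfies the hypotheses of Proposition \ref{abel}.

\begin{lemma}\label{line}
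If $\eta|_\ell$ is a constant multiple of $dF/F$, with $F$ as in Proposition \ref{abel}, then $\F$ is algebraically integrable.
\end{lemma}

\begin{proof}
We may assume that the constant is $1$. Let $U$ be the connected cover of $\PP^2\setminus\Gamma$, of degree one or two, defined by $\prod P_i^{a_i}$. By the Zariski--Lefschetz theorem, $\pi_1(\ell\setminus\Gamma)$ surjects onto $\pi_1(\PP^2\setminus\Gamma)$. The same then holds for the covers. So all periods of $\eta$ on $U$ lie in $2\pi i\Z$, and $\exp\int\eta$ is single valued on $U$.

At a general point of a curve over $\Gamma$, the closed form $\eta$ has at most a simple pole. Hence $\exp\int\eta$ extends meromorphically to the normal projective cover of $\PP^2$. It is therefore algebraic over $\C(x,y)$. The coefficients of its minimal polynomial are constant along the leaves, and they are not all constant.
\end{proof}

\subsection{An algorithm for algebraic integrability}

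\begin{algorithm}\label{alg}
$ $\smallskip

\textbf{Input:} A $1$-form $\omega$ over a number field $k$, defining a foliation $\F$ of degree $d\geq1$, and an integer $E\geq0$ which bounds the defect of $\F$ if $\F$ is integrable.

\textbf{Output:} $0$ if $\F$ is not algebraically integrable. Otherwise, either a rational first integral (possibly as a product of powers), or a closed form $\eta$ such that a rational first integral is a trigonometric or elliptic function of $\int\eta$.\smallskip

\begin{enumerate}[label=(\arabic*)]
\item Set $M=42(112\,dE+d+2)$ and compute $\mathcal E_M$. If $\mathcal E_M=0$, return the first integral described in Subsection \ref{comp}.
\item Compute the irreducible factors $P_i\in k[x,y]$ of $\mathcal E_M$ for which $\kappa_i=v(P_i)/P_i$ is a polynomial. If $\sum b_i\kappa_i=0$ for integers $b_i$ not all zero, return $\prod P_i^{b_i}$.
\item Solve $\sum a_i\kappa_i=\operatorname{div}v$ in rational numbers $a_i$. Return $0$ unless there is a solution with all $12a_i\in\Z$ and $\sum|a_i|\deg P_i\leq M$. Set $\eta=\omega/\prod P_i^{a_i}$.
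\item If $\eta$ is of the first kind and the test of Proposition \ref{elltest} succeeds, return $\eta$.
\item If $\eta$ is of the third kind and the test of Proposition \ref{abel} succeeds for $\eta|_\ell$, return $\eta$.
\item Return $0$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Justification of Algorithm \ref{alg}]
The equation in Step (3) says that $\eta$ is closed. So, if the output is not $0$, then $\F$ is algebraically integrable. This is clear in Steps (1) and (2). It follows from Theorem \ref{ell} in Step (4), and from Lemma \ref{line} in Step (5).

Conversely, assume that $\F$ is integrable and that Step (3) is reached. Then $N>M$, so Theorem \ref{bound} applies. Each non-zero $a_C$ has absolute value at least $1/6$. So the curves with $a_C\neq0$ have total degree at most $6(224\,de+d+2)\leq M$, and their equations divide $\mathcal E_M$. By Part (d) of the theorem, they give a solution of the equation in Step (3) which satisfies the stated conditions. By Step (2), this is the only solution. Thus the algorithm finds the form $\eta$ of the theorem.

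For the last four lists, $\eta$ is of the first kind and Step (4) succeeds by Theorem \ref{ell}. For the first two, $\eta$ is of the third kind and is pulled back from a form with two simple poles on a rational curve. So it is a constant multiple of a logarithmic derivative, and Step (5) succeeds. Finally, the inverse of the integral $\int dt/\prod(t-t')^{1-1/m_{t'}}$ is elliptic in the first case and trigonometric in the second. This gives the description of the output.
\end{proof}

\begin{corollary}\label{main}
Algorithm \ref{alg} runs in deterministic time polynomial in $E$ and in the size of $(k,\omega)$. In particular, algebraic integrability of a plane foliation over a number field can be decided:
\begin{enumerate}[label=(\alph*)]
\item given a bound $n$ for the number of points of $\mathcal B_\F$, in time polynomial in $n$ and in the size of $(k,\omega)$;
\item if the singularities are non-degenerate, from $\omega$ alone, in time polynomial in the size of $(k,\omega)$ and in the largest modulus of an eigenvalue ratio.
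\end{enumerate}
\end{corollary}

\begin{proof}
Steps (1)--(3) take polynomial time by Subsection \ref{comp}. So do Steps (4) and (5), by Propositions \ref{elltest} and \ref{abel}.

For (a), take $E=n(d+n+1)^2$, by Lemma \ref{defect}(a). For (b), compute the eigenvalue ratios at the $d^2+d+1$ singular points by elimination. If one of them is irrational, then $\F$ is not integrable. Otherwise, take for $E$ the ceiling of the sum in Lemma \ref{defect}(b).
\end{proof}

\section{Examples}\label{sec4}

The first two examples show that Steps (4) and (5) are needed. The last one concerns the role of the defect.

\begin{example}
Consider Lins Neto's family \cite{LN}
\[
v=(x^3-1)(x-\alpha y^2)\,\partial_x+(y^3-1)(y-\alpha x^2)\,\partial_y,\qquad\alpha^3\neq1 .
\]
Here $d=4$. There are $12$ radial points and $9$ saddles with $\lambda=3$, so $e=12$. The family contains members with primitive first integrals of arbitrarily large degree. A direct computation of cofactors shows that
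\[
\eta=\omega\big/\big((x^3-1)(y^3-1)(x^3-y^3)\big)^{2/3}
\]
is closed. It is of the first kind. With $E=12$, Algorithm \ref{alg} decides integrability in time polynomial in the size of $\alpha$. The members whose first integral has large degree are recognized in Step (4).
\end{example}

\begin{example}
Let $S\in k[x]$ be squarefree and $R\in k(x)$. On the plane with coordinates $(x,z)$, take
\[
\omega=2S\,dz-\big(S'z+R\,(z^2-S)\big)\,dx .
\]
Then
\[
\frac{\omega}{(z^2-S)\sqrt S}=d\log\frac{z-\sqrt S}{z+\sqrt S}-\frac{R\,dx}{\sqrt S}.
\]
So the foliation is algebraically integrable if and only if $\exp\int R\,dx/\sqrt S$ is algebraic. Thus the torsion problem in Proposition \ref{abel} occurs for every hyperelliptic curve.
\end{example}

\begin{example}\label{exlin}
For a rational function $u(x)$, the foliation $dy+(1+y\,u'/u)\,dx=0$ has the first integral $f=uy+\int u\,dx$.

Take $u=x^n(1-x)^n$, and the primitive of $u$ that vanishes at $0$. Then $d=2$ and $N=2n+1$, and there are two saddles with $\lambda=n$. The fibre $f=0$ consists of a line of multiplicity $n$ and an irreducible curve of degree $n+1$ and multiplicity $1$. Whatever weight $m_0$ is chosen, this fibre contributes at least $(n-1)/2$ to $\sum|a_C|d_C$. So the bounds in Theorem \ref{bound} cannot be made independent of the defect.

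Now take $u=(1-x)^a(1+x)^b/x^{n+1}$, with $a,b,n$ positive integers. The equation has size $O(1+\log abn)$. It is algebraically integrable if and only if $u$ has no residue at $0$, that is, if and only if
\[
\sum_j(-1)^j\binom aj\binom b{n-j}=0 .
\]
An algorithm polynomial in the size of $\omega$ alone would therefore test integer zeros of Krawtchouk polynomials in time polynomial in $\log abn$. We know of no such test.
\end{example}

\end{document}
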